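# Uniform large genus asymptotics for Weil–Petersson volumes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $V_{g,n}$ be the Weil–Petersson volume of the moduli space of hyperbolic surfaces of genus $g$ with $n$ cusps. Its asymptotics are known for fixed $g$. For $n=o(\sqrt g)$ they are known up to a constant, which Zograf conjectured to be $1/\sqrt\pi$. We obtain an explicit equivalent of $V_{g,n}$ as $g\to\infty$, uniformly over all $n\ge0$. This covers the regime where $n$ is proportional to $g$, and it proves Zograf's conjecture. Following the treatment of the Ewens–Pitman model by Contardi, Dolera and Favaro (2024), we regard the number of cusps as a random variable with a compound Poisson construction, and prove a central and a local limit theorem for it. The normalizing constant is computed by deforming the associated spectral curve into that of the first Painlevé equation.

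## 1 Introduction

For $2g-2+n>0$, let $\overline{\mathcal M}_{g,n}$ be the moduli stack of stable curves, with its classes $\psi_i$ and $\kappa_k$ (Arbarello and Cornalba, 1996). By Wolpert (1983),
$$V_{g,n}=(2\pi^2)^{3g-3+n}\,v_{g,n},\qquad v_{g,n}:=\int_{\overline{\mathcal M}_{g,n}}e^{\kappa_1}.$$
These volumes normalize the Weil–Petersson model of random hyperbolic surfaces, and estimates of them underlie most of what is known about that model.

Two asymptotic regimes have been analysed. For fixed $g$ and $n\to\infty$, Manin and Zograf (2000) proved that
$$v_{g,n}\sim C_g\,n!\,x_c^{-n}\,n^{(5g-7)/2},\tag{1}$$
with $x_c$ defined below. For $g\to\infty$ and $n=o(\sqrt g)$, Mirzakhani and Zograf (2015) proved that
$$V_{g,n}\sim \frac{C_{\rm MZ}}{\sqrt g}\,(2g-3+n)!\,(4\pi^2)^{2g-3+n}\tag{2}$$
for some constant $C_{\rm MZ}\in(0,\infty)$, which their method does not determine. Zograf (2008) had conjectured (2) for fixed $n$, with $C_{\rm MZ}=1/\sqrt\pi$.

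**Remark 1.1.** For general $(g,n)$, the inequalities of Mirzakhani (2013) combined with (2) give $V_{g,n}=(2g+n)!\,e^{O(g+n)}$. When $n$ is proportional to $g$, we are not aware of an earlier determination even of the exponential rate.

### 1.1 Our contributions

Let $J(y):=J_0(2\sqrt y)=\sum_{k\ge0}(-y)^k/(k!)^2$, and let $y_c\approx1.446$ be its first zero. Put $x_c:=\int_0^{y_c}J$. For $x\in[0,x_c)$, define $y=y(x)\in[0,y_c)$ by $x=\int_0^yJ$. Let $E=E(x)$ be the smallest zero in $(y,\infty)$ of
$$E\mapsto\rho(y,E):=\int_y^E\frac{J(u)}{\sqrt{E-u}}\,\mathrm du,$$
and put $\ell:=E-y$. Define
$$\mathfrak a(x):=2^{3/2}\int_y^EJ(u)\sqrt{E-u}\,\mathrm du,\qquad \mathfrak h(x):=\left(\frac{\mathfrak a(x)}{\sqrt2\,\ell^2\,|\partial_E\rho(y,E)|}\right)^{1/2},$$
$$\mathfrak m(x):=-\frac{x\,\mathfrak a'(x)}{\mathfrak a(x)},\qquad \mathfrak s^2(x):=x\,\mathfrak m'(x).$$
Lemmas 2.4 and 3.1 show that these are well defined and that $\mathfrak m$ is an increasing bijection from $[0,x_c)$ onto $[0,\infty)$.

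For $g\ge2$, write $\chi:=2g-2$ and introduce the random number of cusps $N_{g,x}$ by
$$Z_g(x):=\sum_{n\ge0}v_{g,n}\frac{x^n}{n!},\qquad P[N_{g,x}=n]=\frac{v_{g,n}\,x^n}{n!\,Z_g(x)}.$$

**Theorem 1.2.** *As $g\to\infty$, the following hold.*

*i) Uniformly in $x\in[0,x_c)$,*
$$Z_g(x)=\frac{\Gamma(2g-\frac52)}{2(2\pi)^{3/2}}\;\frac{\mathfrak h(x)}{\mathfrak a(x)^{\chi}}\,\big[1+O(1/g)\big].\tag{3}$$

*ii) For every fixed $n\ge0$,*
$$V_{g,n}=\frac{(2g-3+n)!\,(4\pi^2)^{2g-3+n}}{\sqrt{\pi g}}\,\big[1+O_n(1/g)\big].\tag{4}$$

*iii) Let $x=x_g\in(0,x_c)$ satisfy $gx_g\to\infty$, and put $\varsigma:=\sqrt\chi\,\mathfrak s(x)$. Then*
$$\frac{N_{g,x}-\chi\mathfrak m(x)}{\varsigma}\xrightarrow{\ w\ }\mathcal N(0,1)\tag{5}$$
*and*
$$\sup_{n\ge0}\left|\varsigma\,P[N_{g,x}=n]-\frac1{\sqrt{2\pi}}\,e^{-(n-\chi\mathfrak m(x))^2/(2\varsigma^2)}\right|\to0.\tag{6}$$

*iv) Uniformly in $n\ge0$, with $x$ the solution of $\mathfrak m(x)=n/\chi$,*
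$$V_{g,n}\sim(2\pi^2)^{3g-3+n}\,\frac{\Gamma(2g-\frac52)}{2(2\pi)^{3/2}}\,\Big(\frac n{ex}\Big)^n\,\frac{\mathfrak h(x)}{\mathfrak a(x)^{\chi}}\,\frac{\sqrt{\mathfrak m(x)}}{\mathfrak s(x)}.\tag{7}$$
*For $n=0$, both $(n/(ex))^n$ and $\sqrt{\mathfrak m}/\mathfrak s$ are read as $1$.*

Formula (4) is Zograf's conjecture. Formulas (1) and (7) together give the asymptotics of $V_{g,n}$ along every sequence with $2g+n\to\infty$.

The plan of the proof is taken from Contardi, Dolera and Favaro (2024). They study the number of blocks of an Ewens–Pitman partition when its parameter is proportional to the sample size, and they derive a central limit theorem (CLT) from a compound Poisson construction with a latent mixing variable. Here $N_{g,x}$ is the sum of a compound Poisson variable, of intensity proportional to $g$, and an independent mixture indexed by a random partition of $3g-3$.

This construction is used twice. It turns $Z_g(x)$ into a single integral over $\overline{\mathcal M}_{g,0}$, and it provides the smoothing that leads from the CLT (5) to the local limit theorem (LLT) (6). To evaluate the integral, we place it in a family that also contains a case governed by Painlevé I, and we integrate its logarithmic derivative along the family.

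### 1.2 Related work

The first estimates of the growth of $V_{g,n}$ in $g$ include those of Grushevsky (2001) and Schumacher and Trapani (2001). Mirzakhani (2013) found the limits of ratios of neighbouring volumes for fixed $n$. Appendix A adapts her arguments, and those of Mirzakhani and Zograf (2015), to a family of $\kappa$-integrals. For $\psi$-class intersection numbers, Aggarwal (2021) obtained large genus asymptotics in the range $n=o(\sqrt g)$.

The value $1/\sqrt\pi$ agrees with non-rigorous matrix model calculations (Saad, Shenker and Stanford, 2019). Proposition 2.3 below has the one-instanton form predicted by Mariño, Schiappa and Weiss (2008).

Generating functions in the number of cusps, and their expression through Bessel functions, go back to Kaufmann, Manin and Zagier (1996) and Manin and Zograf (2000). The corresponding spectral curve appears in Budd and Zonneveld (2024). Budd and Lions (2025) use a random number of cusps, growing much faster than $g$, to study length spectra. For discrete surfaces, the analogous two-parameter problem is studied by Budzinski and Louf (2021) and by Elvey Price, Fang, Louf and Wallner (2025).

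### 1.3 Organization of the paper

Section 2 proves parts i) and ii) of Theorem 1.2, and Section 3 proves parts iii) and iv). Section 4 lists some remaining questions. Two technical lemmas are proved in Appendices A and B.

The letters $c,C$ denote positive constants that may change from line to line, and $f\asymp f'$ means $cf'\le f\le Cf'$. All constants, including those in $O(\cdot)$, are absolute unless they carry a subscript $n$.

## 2 Proof of Theorem 1.2, parts i) and ii)

Section 2.1 gives the compound Poisson construction. Section 2.2 evaluates a family of $\kappa$-integrals, and Section 2.3 deduces (3) and (4).

### 2.1 The compound Poisson construction

Define $s_0(x),s_1(x),\dots$ through the following identity of formal series in $\xi$:
$$\exp\Big(-\sum_{k\ge0}s_k(x)\xi^k\Big)=\sum_{k\ge0}J^{(k)}(y(x))\,\xi^k.\tag{8}$$
Thus $s_0=-\log J(y)=x+O(x^2)$, and $s_k(0)=\delta_{k,1}$ for all $k$.

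**Proposition 2.1.** *The functions $y$ and $s_k$ are power series in $x$ with non-negative coefficients, convergent for $|x|<x_c$. In this disc,*
$$Z_g(x)=e^{\chi s_0(x)}\int_{\overline{\mathcal M}_{g,0}}\exp\Big(\sum_{k\ge1}s_k(x)\kappa_k\Big).\tag{9}$$
*Consequently, for $x\in(0,x_c)$,*
$$N_{g,x}\overset d=\mathsf C+\sum_{k\ge1}\sum_{i=1}^{M_k}Y_{k,i},\tag{10}$$
*where $\mathsf C$, the vector $M=(M_k)_{k\ge1}$ and the $Y_{k,i}$ are independent. The variable $\mathsf C$ is compound Poisson with generating function $z\mapsto e^{\chi[s_0(xz)-s_0(x)]}$, the variable $Y_{k,i}$ has generating function $z\mapsto s_k(xz)/s_k(x)$, and $\sum_kkM_k=3g-3$.*

*Proof.* For $s=(s_0,s_1,\dots)$, put
$$\Phi_n(s):=\int_{\overline{\mathcal M}_{g,n}}\exp\Big(\sum_{k\ge0}s_k\kappa_k\Big),\qquad \sum_{k\ge0}p_k(s)\xi^k:=\exp\Big(\sum_{k\ge0}s_k\xi^k\Big),$$
where $\kappa_0=2g-2+n$. The map $\pi$ that forgets the last marked point satisfies $\kappa_k=\pi^*\kappa_k+\psi_{n+1}^k$ and $\pi_*\psi_{n+1}^{k+1}=\kappa_k$ (Arbarello and Cornalba, 1996). Therefore
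$$\Phi_{n+1}=\mathcal D\Phi_n,\qquad\mathcal D:=\sum_{k\ge0}p_{k+1}(s)\,\partial/\partial s_k.$$

Let $\phi$ be the series (8). Since $y'=1/J(y)$, we have $\partial_x\phi=(\phi-J(y))/(\xi J(y))$. Hence $-\partial_x\log\phi=(1/\phi-1/J(y))/\xi$, that is, $s_k'(x)=p_{k+1}(s(x))$. So $s(x)$ is an integral curve of $\mathcal D$, and the $n$-th derivative of $\Phi_0(s(x))$ at $x=0$ equals $\Phi_n(s(0))=v_{g,n}$. This proves (9) at the level of Taylor series.

Each $p_k$ is $e^{s_0}$ times a polynomial with non-negative coefficients. Hence all derivatives of $s_k$ at $0$ are non-negative, and the same holds for $y$ because $y'=e^{s_0}$. These functions are real analytic on $[0,x_c)$, so Pringsheim's theorem gives convergence for $|x|<x_c$.

Finally, $\int_{\overline{\mathcal M}_{g,0}}\kappa_{k_1}\cdots\kappa_{k_r}\ge0$. Indeed, this is an intersection number of nef classes, namely the relative dualizing classes on the $r$-fold fibre power of the universal curve. Expanding the exponential in (9) gives (10), with $P[M=m]$ proportional to $\big(\int\prod_k\kappa_k^{m_k}\big)\prod_ks_k(x)^{m_k}/m_k!$. ∎

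### 2.2 A family of $\kappa$-integrals

Given a series $\eta(w)=\sum_k\eta_kw^k$ with $\eta_0=1$, define numbers $\sigma_k$ by
$$\exp\Big(-\sum_{k\ge1}\sigma_k\xi^k\Big)=\sum_{k\ge0}(2k+1)!!\,\eta_k\,\xi^k,$$
and put
$$[d_1,\dots,d_n]_g:=\prod_{i=1}^n(2d_i+1)!!\int_{\overline{\mathcal M}_{g,n}}\exp\Big(\sum_{k\ge1}\sigma_k\kappa_k\Big)\prod_{i=1}^n\psi_i^{d_i}.$$
The bracket is zero if $2g-2+n\le0$ or some $d_i<0$. Write $W_{g,n}:=[0,\dots,0]_g$, with $n$ zeros, and $F_g(\eta):=W_{g,0}$.

We use the shift formula of Manin and Zograf (2000). It states that the last integral equals $\partial_{t_{d_1}}\cdots\partial_{t_{d_n}}$ of the genus $g$ Witten–Kontsevich potential, evaluated at
$$t_0=t_1=0,\qquad t_{k+1}=-(2k+1)!!\,\eta_k\quad(k\ge1).\tag{11}$$
Differentiation in $\eta_k$, for $k\ge1$, and the dilaton equation, for $2g-2+n>0$, then give
$$\frac{\partial F_g}{\partial\eta_k}=-\frac{[k+1]_g}{2k+3},\qquad\sum_{k\ge0}\frac{\eta_k}{2k+3}\,[k+1,d_1,\dots,d_n]_g=(2g-2+n)\,[d_1,\dots,d_n]_g.\tag{12}$$

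Let $\mathcal E$ be the class of entire functions
$$\eta(w)=(1-w)\prod_{j\ge2}(1-\beta_jw),\qquad0\le\beta_j\le(j-\tfrac12)^{-2}.$$
For $\eta\in\mathcal E$, set
$$b(w)=\sum_kb_kw^k:=\frac{1-w}{\eta(w)},\qquad A:=2\int_0^1z^2\eta(z^2)\,\mathrm dz=2\sum_k\frac{\eta_k}{2k+3},\qquad B:=b(1)=-\frac1{\eta'(1)}.$$
We have $\prod_{j\ge2}(1-(j-\frac12)^{-2})=\frac13$. Together with Cauchy's estimate on $|w|=2$, this gives
$$\tfrac4{45}\le A\le\tfrac4{15},\qquad1\le B\le3,\qquad|\eta_k|\le C2^{-k},\qquad0\le b_k\le C2^{-k}.\tag{13}$$

**Lemma 2.2.** *Uniformly in $\eta\in\mathcal E$ and $k\ge0$, as $g\to\infty$,*
$$\frac{W_{g,n+1}}{W_{g,n}}=\frac{4g}A\,\big[1+O_n(1/g)\big]\qquad(n\ge0),\tag{14}$$
$$\frac{[k+1]_g}{[1]_g}=1-\frac A{2g}\Big(B\,\frac{k(k-1)}2+b'(1)\,k\Big)+O\Big(\frac{k^4}{g^2}\Big).\tag{15}$$

The proof is in Appendix A.

**Proposition 2.3.** *Uniformly in $\eta\in\mathcal E$,*
$$F_g(\eta)=\frac{\Gamma(2g-\frac52)}{2(2\pi)^{3/2}}\;\frac{\sqrt B}{A^{2g-5/2}}\,\big[1+O(1/g)\big].\tag{16}$$

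*Proof.* **Step 1: the case $\eta(w)=1-w$.** Here $A=4/15$ and $B=1$, and the only non-zero variable in (11) is $t_2=3$. By Itzykson and Zuber (1992),
$$\int_{\overline{\mathcal M}_{g,3g-3}}\psi_1^2\cdots\psi_{3g-3}^2=\frac{(3g-3)!\;q_g}{24^g(5g-5)(5g-3)},$$
where $q_2=98$ and $q_g=50(g-1)^2q_{g-1}+\frac12\sum_{h=2}^{g-2}q_hq_{g-h}$ for $g\ge3$.

The numbers $-q_g/96^g$ are the coefficients of $z^{(1-5g)/2}$ in the formal solution $\sqrt z+\cdots$ of the Painlevé I equation $U^2-U''/6=z$. By Kapaev (2004) (see Dubrovin, Yang and Zagier (2017) for this normalization),
$$\frac{q_g}{50^g\,((g-1)!)^2}\longrightarrow\frac1{2\pi^2}\sqrt{\frac35}.$$
The recursion shows that the increments of this bounded sequence are $O(g^{-4})$. Hence
$$F_g(1-w)=\frac{3^{3g-3}\,q_g}{24^g(5g-5)(5g-3)}=\frac{\sqrt{3/5}}{1350\,\pi^2}\Big(\frac{15}2\Big)^{2g}\frac{((g-1)!)^2}{g^2}\,\big[1+O(1/g)\big].$$
Since $\Gamma(2g-\frac52)=2^{2g-7/2}\pi^{-1/2}g^{-2}((g-1)!)^2[1+O(1/g)]$, this is (16).

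**Step 2: deformation.** For $\tau\in[0,1]$, replace every $\beta_j$ by $\tau\beta_j$. This is a path in $\mathcal E$ from $1-w$ to the given function. Write $\eta$ for the current point of the path, and use a dot for $\partial_\tau$. Then $\dot\eta(0)=\dot\eta(1)=0$ and $|\dot\eta_k|\le C2^{-k}$.

For a series $f=\sum_kf_kw^k$, put
$$L(f):=\sum_{k\ge0}\frac{f_k}{2k+3}\,\frac{[k+1]_g}{[1]_g},\qquad I(f):=\sum_{k\ge0}\frac{f_k}{2k+3}.$$
By (12),
$$\partial_\tau\log F_g=-(2g-2)\,\frac{L(\dot\eta)}{L(\eta)}.\tag{17}$$

Suppose that $f(1)=0$ and $|f_k|\le C2^{-k}$. Insert (15) into $L(f)$ and use
$$\frac k{2k+3}=\frac12-\frac{3/2}{2k+3},\qquad\frac{k(k-1)}{2k+3}=\frac k2-\frac54+\frac{15/4}{2k+3}.$$
This gives
$$L(f)=\Big(1-\frac\gamma g\Big)I(f)-\frac{AB}{8g}\,f'(1)+O(g^{-2}),$$
where $\gamma=\frac A2\big(\frac{15}8B-\frac32b'(1)\big)$ is bounded and does not depend on $f$.

For $f=\eta$ we have $I(f)=A/2$ and $Bf'(1)=-1$. For $f=\dot\eta$ we have $I(f)=\dot A/2$ and $Bf'(1)=\dot B/B$. Therefore
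$$\frac{L(\dot\eta)}{L(\eta)}=\frac{\dot A}A\Big(1-\frac1{4g}\Big)-\frac{\dot B}{4gB}+O(g^{-2}),$$
and (17) becomes
$$\partial_\tau\log F_g=-\Big(2g-\frac52\Big)\frac{\dot A}A+\frac{\dot B}{2B}+O(1/g),$$
uniformly in $\tau$. Integrating over $[0,1]$ and using Step 1 proves (16). ∎

### 2.3 Asymptotic expansions (3) and (4)

**Lemma 2.4.** *For $x\in[0,x_c)$, the zero $E(x)$ exists, is simple and depends analytically on $x$. The function*
$$\eta^x(w):=\frac1{J(y)}\int_0^1J\big(y+\ell w(1-v^2)\big)\,\mathrm dv$$
*belongs to $\mathcal E$, and its parameters satisfy $\sum_j\beta_j\le C\ell$.*

The proof is in Appendix B. For the rest of the main text, $A$ and $B$ refer to $\eta^x$, and we abbreviate $J=J(y)$.

Since $\int_0^1(1-v^2)^k\mathrm dv=2^kk!/(2k+1)!!$, we have
$$(2k+1)!!\,\eta^x_k=(2\ell)^kJ^{(k)}(y)/J.\tag{18}$$
Comparison with (8) shows that $\sigma_k=(2\ell)^ks_k(x)$. As $\overline{\mathcal M}_{g,0}$ has dimension $3g-3$, formula (9) reads
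$$Z_g(x)=\big(J\,(2\ell)^{3/2}\big)^{-\chi}F_g(\eta^x).\tag{19}$$

A change of variables gives $\rho(y,y+\ell w)=2\sqrt{\ell w}\,J\,\eta^x(w)$ for $w>0$. Integrating this identity over $w\in[0,1]$, and differentiating it at $w=1$, we obtain
$$\mathfrak a=J\,(2\ell)^{3/2}A,\qquad\partial_E\rho(y,E)=-\frac{2J}{B\sqrt\ell},\qquad\mathfrak h^2=AB.\tag{20}$$
Equations (16), (19) and (20) prove (3).

At $x=0$ we have $\eta^0(w)=\sin(\pi\sqrt w)/(\pi\sqrt w)$, and
$$\ell=\frac{\pi^2}4,\qquad A=\frac2{\pi^2},\qquad B=2,\qquad\mathfrak a=\frac\pi{\sqrt2},\qquad\mathfrak h=\frac2\pi.$$
Thus (3) gives
$$V_{g,0}=\frac{(4\pi^2)^{2g-2}\,\Gamma(2g-\frac52)}{\pi(2\pi)^{3/2}}\,\big[1+O(1/g)\big],$$
which is (4) for $n=0$. For $\eta^0$ we also have $W_{g,n}=(\pi^2/2)^{3g-3+n}v_{g,n}$, so (14) yields
$$v_{g,n}=(4g)^n\,v_{g,0}\,\big[1+O_n(1/g)\big].\tag{21}$$
This proves (4) for every fixed $n$. ∎

## 3 Proof of Theorem 1.2, parts iii) and iv)

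Section 3.1 estimates $\mathfrak m$ and $\mathfrak s^2$. Sections 3.2 and 3.3 prove the CLT and the LLT, and Section 3.4 deduces (7). We write $\delta:=x_c-x$.

### 3.1 The functions $\mathfrak m$ and $\mathfrak s^2$

**Lemma 3.1.** *We have $\mathfrak a'=-\sqrt{8\ell}$ and $\mathfrak s^2=\mathfrak m+\varkappa\,\mathfrak m^2$, where $\varkappa:=1-A(2+B)/4\in[\frac23,1]$. The functions $\varkappa$ and $\mathfrak h$ extend to positive continuous functions on $[0,x_c]$. Moreover,*
$$J^2\asymp\delta,\qquad\mathfrak m\asymp x/\delta,\qquad\mathfrak s^2\asymp x/\delta^2.\tag{22}$$

*Proof.* Differentiate the definition of $\mathfrak a$, using $\rho(y,E)=0$ and $y'=1/J$. This gives $\mathfrak a'=-\sqrt{8\ell}$, so that $\mathfrak m=x/(J\ell A)$ by (20).

Next, $\partial_y\rho=-J/\sqrt\ell$, so (20) gives $\mathrm dE/\mathrm dy=-B/2$. Hence $\ell'=-(1+B/2)/J$ and
$$\frac{x^2\mathfrak a''}{\mathfrak a}=\frac{A(2+B)}4\,\mathfrak m^2.$$
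Since $\mathfrak s^2=\mathfrak m+\mathfrak m^2-x^2\mathfrak a''/\mathfrak a$, the formula for $\mathfrak s^2$ follows. The range of $\varkappa$ follows from (13).

On $[0,y_c]$ we have $\frac14\le-J'\le1$. Therefore $J\asymp y_c-y$ and $\delta\asymp(y_c-y)^2$. By (18),
$$-\frac{2\ell J'(y)}{3J}=-\eta^x_1=1+\sum_j\beta_j\in[1,2],$$
so $\ell\asymp J$. This proves (22).

As $x\uparrow x_c$ we have $\ell\to0$, so $\eta^x\to1-w$ locally uniformly by Lemma 2.4. Thus $A$ and $B$ extend continuously to $x_c$. ∎

In particular, $\mathfrak m$ increases strictly from $0$ to $\infty$.

### 3.2 CLT (5)

We use a quasi-power argument (Hwang, 1998), on the real line only. Fix $r\in\mathbb R$ and put $t:=r/\varsigma$. By (22), $|t|/\delta\le C|r|/\sqrt{gx}\to0$. In particular $xe^{t}<x_c$ for large $g$.

We have $\mathrm d\log\mathfrak m/\mathrm d\log x=\mathfrak s^2/\mathfrak m\le C/\delta$. It follows that $\mathfrak m(xe^{t'})\sim\mathfrak m(x)$ uniformly in $|t'|\le|t|$. The uniform continuity of $\varkappa$ and $\mathfrak h$ then gives $\mathfrak s^2(xe^{t'})\sim\mathfrak s^2(x)$ and $\mathfrak h(xe^{t'})\sim\mathfrak h(x)$.

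The function $\Lambda(t'):=-\log\mathfrak a(xe^{t'})$ has first derivative $\mathfrak m(xe^{t'})$ and second derivative $\mathfrak s^2(xe^{t'})$. By (3) and Taylor's formula,
$$\log\mathbb E\big[e^{t(N_{g,x}-\chi\mathfrak m(x))}\big]=\chi\big[\Lambda(t)-\Lambda(0)-t\Lambda'(0)\big]+o(1)=\frac{r^2}2+o(1).$$
Convergence of moment generating functions implies (5). ∎

### 3.3 LLT (6)

We now use the summand $\mathsf C$ in (10). Passing from a CLT to an LLT through an independent smoothing summand is a classical device; see Davis and McDonald (1995).

Write $s_0(x)=\sum_{k\ge1}\gamma_kx^k$, where $\gamma_k\ge0$ and $\gamma_1=1$. By (10),
$$\big|\mathbb E[e^{i\theta N_{g,x}}]\big|\le e^{-\chi q(\theta)},\qquad q(\theta):=\sum_{k\ge1}\gamma_kx^k(1-\cos k\theta)=\log\frac{|J(y(xe^{i\theta}))|}{J(y(x))}.\tag{23}$$

The only zero of $J$ in the disc $|u|\le y_c$ is the simple zero $y_c$. So $|J(u)|\asymp|y_c-u|$ in that disc. For complex $x'$ with $|x'|<x_c$, Proposition 2.1 gives $|y(x')|<y_c$. Hence
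$$|x_c-x'|=\Big|\int_{y(x')}^{y_c}J\Big|\le C\,|J(y(x'))|^2.$$
Together with (22), this shows that $e^{-2q(\theta)}\le C\delta/|\theta|$ for $x\ge x_c/2$ and $0<|\theta|\le\pi$. Equivalently, for an absolute constant $H$ and the same $x$ and $\theta$,
$$q(\theta)\ge1+\tfrac12\log\frac{|\theta|}{H\delta}.\tag{24}$$

Put $\delta_0:=\min(x_c/2,\pi/(2H))$. There are two cases.

* **The case $\delta>\delta_0$.** Here $q(\theta)\ge x(1-\cos\theta)\ge c\,\mathfrak s^2\theta^2$ on $[-\pi,\pi]$, by (22).

* **The case $\delta\le\delta_0$.** For $0<|\theta|\le H\delta$, choose $j\ge0$ with $H\delta\le2^j|\theta|\le2H\delta$. The series in (23) shows that $q(2\theta)\le4q(\theta)$. So (24) gives $q(\theta)\ge4^{-j}\ge\theta^2/(2H\delta)^2\ge c\,\mathfrak s^2\theta^2$. On the remaining range, (22) and (24) give
$$\varsigma\int_{H\delta\le|\theta|\le\pi}e^{-\chi q(\theta)}\,\mathrm d\theta\le C\sqrt\chi\,e^{-\chi}\to0.$$

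Let $\varphi_g$ be the characteristic function of the variable in (5). On $[-\pi\varsigma,\pi\varsigma]$ we have shown that $|\varphi_g(r)|\le e^{-cr^2}$, except on a set where the integral of $|\varphi_g|$ tends to $0$. By (5), $\varphi_g(r)\to e^{-r^2/2}$ pointwise, and $\varsigma\to\infty$. Dominated convergence gives
$$\int_{\mathbb R}\big|\varphi_g(r)\mathbf 1_{\{|r|\le\pi\varsigma\}}-e^{-r^2/2}\big|\,\mathrm dr\to0,$$
and Fourier inversion yields (6). ∎

### 3.4 Asymptotic formula (7)

By (3), formula (7) is equivalent to
$$v_{g,n}\sim\Big(\frac n{ex}\Big)^n\,Z_g(x)\,\frac{\sqrt{\mathfrak m(x)}}{\mathfrak s(x)}.\tag{25}$$
After passing to subsequences, it suffices to consider $n\to\infty$ and $n$ fixed.

If $n\to\infty$, then $gx\to\infty$ by (22). Applying (6) at the point $n=\chi\mathfrak m(x)$ gives $v_{g,n}\sim n!\,x^{-n}Z_g(x)/(\sqrt{2\pi\chi}\,\mathfrak s(x))$. Stirling's formula turns this into (25).

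If $n=0$, then (25) is an identity. If $n\ge1$ is fixed, note that $\mathfrak a'(0)/\mathfrak a(0)=-2$. Therefore $x\sim n/(2\chi)$, $\sqrt{\mathfrak m}/\mathfrak s\to1$, and $Z_g(x)\sim e^nv_{g,0}$ by (3). The right-hand side of (25) is then equivalent to $(2\chi)^nv_{g,0}$, and (21) completes the proof. ∎

**Corollary 3.2.** *As $g\to\infty$, uniformly in $n\ge0$ and with $x$ as in (7),*
$$\frac{V_{g-1,n+2}}{V_{g,n}}\sim\frac{4\ell(x)}{\pi^2}.$$

*Proof.* For fixed $n$, both sides tend to $1$ by (4). Let $n\to\infty$, and put $S(\chi,n):=-n\log x-\chi\log\mathfrak a(x)$, where $\mathfrak m(x)=n/\chi$. Then $\partial_nS=-\log x$ and $\partial_\chi S=-\log\mathfrak a$.

Along the segment from $(\chi,n)$ to $(\chi-2,n+2)$, the quantity $\mathfrak m$ changes by a factor $1+o(1)$. By Lemma 3.1, so do $x$, $\mathfrak a$, $\mathfrak h$ and $\mathfrak s$. Hence (7) gives $v_{g-1,n+2}/v_{g,n}\sim(n\mathfrak a/(\chi x))^2=8\ell$. Dividing by $2\pi^2$ gives the claim. ∎

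## 4 Discussion

Theorem 1.2 gives the leading term of $V_{g,n}$ for large genus and any number of cusps. The error in (3) is $O(1/g)$, but we have not obtained a rate in (6) or (7). A natural way to get one is to extend Proposition 2.3 to complex $x$, which should also give a Berry–Esseen bound for $N_{g,x}$.

Corollary 3.2 shows that the ratio $V_{g-1,n+2}/V_{g,n}$ has a limit strictly between $0$ and $1$ when $n/g$ converges in $(0,\infty)$. To study short geodesics in this regime, one also needs volumes with finitely many geodesic boundaries. We leave that extension open.

## Appendices

### A Technical results related to Lemma 2.2

Throughout this appendix, $\eta$ is an arbitrary element of $\mathcal E$. We write
$$u_g:=W_{g,2},\qquad Q_g:=\sum_{h=1}^{g-1}u_hu_{g-h}.$$

#### A.1 Recursions

We evaluate at (11) two standard forms of the Witten–Kontsevich theorem (Witten, 1991; Kontsevich, 1992; Dijkgraaf, Verlinde and Verlinde, 1991). For $\mathbf d=(d_2,\dots,d_n)$ and $m\ge0$, the Virasoro constraints read
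$$\sum_{k\ge0}\eta_k\,[m+k,\mathbf d]_g=R_g(m;\mathbf d),$$
where
$$R_g(m;\mathbf d):=\sum_{j=2}^n(2d_j+1)\,[m+d_j-1,\mathbf d\setminus d_j]_g+\frac12\sum_{i+i'=m-2}\Big([i,i',\mathbf d]_{g-1}+\sum_{\substack{0\le h\le g\\I\sqcup I'=\{2,\dots,n\}}}[i,\mathbf d_I]_h\,[i',\mathbf d_{I'}]_{g-h}\Big).\tag{A.1}$$
The two exceptions are $R_0(0;0,0):=1$ and $R_1(1):=1/8$.

The first KdV equation, in the integrated form $\langle\!\langle\tau_0\tau_1\rangle\!\rangle=\frac1{12}\langle\!\langle\tau_0^4\rangle\!\rangle+\frac12\langle\!\langle\tau_0^2\rangle\!\rangle^2$, reads
$$[1,0]_g=\tfrac14W_{g-1,4}+\tfrac32Q_g\qquad(g\ge1).\tag{A.2}$$

Write $1/\eta(w)=\sum_ka_kw^k$, so that $a_k=b_0+\dots+b_k\in[1,3]$. Brackets vanish when an index is large, so the Virasoro constraints can be inverted:
$$[m,\mathbf d]_g=\sum_{k\ge0}a_kR_g(m+k;\mathbf d),\qquad[m,\mathbf d]_g-[m+1,\mathbf d]_g=\sum_{k\ge0}b_kR_g(m+k;\mathbf d).\tag{A.3}$$
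By induction on $2g-2+n$, all brackets are non-negative. By the second identity and symmetry, they are non-increasing in each index. In particular, $0\le[d_1,\dots,d_n]_g\le W_{g,n}$.

#### A.2 Bounds up to constants

We claim that, whenever $2g-2+n>0$,
$$W_{g,n+1}\asymp[1,0,\dots,0]_g\asymp(2g-2+n)\,W_{g,n},\tag{A.4}$$
where the middle bracket has $n$ zeros.

Write $R(m):=R_g(m;0,\dots,0)$, with $n$ zeros, and $\Sigma:=\sum_{m\ge1}R(m)$. Since $R(0)=0$, (A.3) gives
$$\Sigma\le[1,0,\dots,0]_g\le W_{g,n+1}\le3\Sigma.$$
By (12) and (13), $(2g-2+n)W_{g,n}\le CW_{g,n+1}$.

For the reverse bound, (12) and (A.3) give $(2g-2+n)W_{g,n}=\sum_{m\ge0}\omega_mR(m+1)$. Here, with $\beta_1:=1$,
$$\sum_m\omega_mw^m=\int_0^1z^2\,\frac{\eta(wz^2)}{\eta(w)}\,\mathrm dz=\int_0^1z^2\prod_{j\ge1}\Big(1+(1-z^2)\frac{\beta_jw}{1-\beta_jw}\Big)\mathrm dz.$$
Every factor has non-negative coefficients and constant term $1$. Keeping only $j=1$ shows that $\omega_m\ge2/15$ for all $m$. So $(2g-2+n)W_{g,n}\ge\frac2{15}\Sigma$, which proves (A.4).

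We have $W_{0,3}=1$ and $W_{1,1}=a_1/8$. Hence $u_1\asymp1$, $W_{0,n}\le C_n$, and $W_{g,n}\asymp_ng^{n-2}u_g$ for $g,n\ge1$. Now (A.2) gives, for $g\ge2$,
$$c\,g^2u_{g-1}\le u_g\le C(g^2u_{g-1}+Q_g),\qquad Q_g\le u_g.\tag{A.5}$$

The sequence $\hat u_g:=u_g/(g!)^2$ therefore satisfies $\hat u_g\le C\sum_{h=1}^{g-1}\hat u_h\hat u_{g-h}$. Comparison with the Catalan numbers gives $u_g\le C^g(g!)^2$. Combining this with the lower bound in (A.5), we find an absolute constant $K$ such that
$$u_hu_{g-h}\le(Kh^2/g^2)^h\,u_g\qquad(1\le h\le g/2).$$

Fix $\varepsilon\in(0,\frac12)$ with $K\varepsilon^2\le\frac14$. The terms with $h\le\varepsilon g$ then sum to $O(u_g/g^2)$. With $Q_g^*:=\sum_{\varepsilon g<h<(1-\varepsilon)g}u_hu_{g-h}$, we obtain
$$Q_g\le Q_g^*+\frac{Cu_g}{g^2},\qquad P_g:=\sum_{1\le h\le g/2}\frac{u_hu_{g-h}}h\le\frac{Cu_g}{g^2}+\frac{CQ_g^*}g\le\frac{Cu_g}g.\tag{A.6}$$

#### A.3 Proof of equation (14)

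Fix $n\ge1$ and let $g\ge2$. We bound the terms of (A.1) in turn.

* The brackets in the first sum are at most $W_{g,n-1}\le C_nW_{g,n}/g$.
* The brackets of genus $g-1$ are at most $W_{g-1,n+1}\le C_nW_{g,n}/g$, by (A.5).
* A product is at most $W_{h,n_1}W_{g-h,n_2}$, where $n_1+n_2=n+1$ and $n_1,n_2\ge1$. By symmetry, assume $h\le g/2$. If $h=0$, then $n_1\ge3$, and the product is at most $C_nW_{g,n}/g^2$. If $h\ge1$, it is at most
$$C_n\,h^{n_1-2}g^{n_2-2}\,u_hu_{g-h}\le C_n\,g^{n-2}\,u_hu_{g-h}/h.\tag{A.7}$$
By (A.6), the sum of these bounds over $h$ is at most $C_nW_{g,n}/g$.

Thus $R_g(m;\mathbf d)\le C_n(m+|\mathbf d|+1)W_{g,n}/g$, where $|\mathbf d|$ is the sum of the entries. Use (A.3) and (13), and raise the indices one unit at a time. This gives
$$0\le1-\frac{[d_1,\dots,d_n]_g}{W_{g,n}}\le C_n\,\frac{(d_1+\dots+d_n)^2}g.\tag{A.8}$$
Inserting (A.8) into (12) yields $(2g-2+n)W_{g,n}=W_{g,n+1}[A/2+O_n(1/g)]$ for every $n\ge0$. This is (14).

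#### A.4 The quadratic term

Put $z_g:=u_g(A/2)^{2g}/(g!)^2$. Apply (A.8), (14) and (A.6) to (A.2). For $g$ larger than an absolute constant, we obtain
$$z_{g-1}\Big(1-\frac Cg\Big)\le z_g\le z_{g-1}\Big(1+\frac Cg\Big)+C\,4^{-\varepsilon g}\sum_{\varepsilon g<h<(1-\varepsilon)g}z_hz_{g-h}.\tag{A.9}$$
Here we used that $\binom gh\ge2^{\varepsilon g}$ in the range of summation. The left inequality and (A.5) give $z_g\ge c\,g^{-C}$.

Let $\bar z_g:=\sup_{\eta\in\mathcal E}z_g$ and $\mu:=\limsup_g\bar z_g^{1/g}$. By Section A.2, $\mu$ is finite. For every $\mu'>\mu$, (A.9) gives
$$\bar z_g\le(1+C/g)\,\bar z_{g-1}+C(\mu')\,g\,(4^{-\varepsilon}\mu')^g.$$
Hence $\mu\le\max(1,4^{-\varepsilon}\mu)$, which forces $\mu\le1$.

It follows that
$$\frac{Q_g^*}{u_g}\le\frac{4^{-\varepsilon g}}{z_g}\sum_{\varepsilon g<h<(1-\varepsilon)g}z_hz_{g-h}$$
is exponentially small, uniformly on $\mathcal E$. By (A.6) and (A.9),
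$$P_g=O(u_g/g^2),\qquad u_g=(2g/A)^2\,u_{g-1}\,\big[1+O(1/g)\big].\tag{A.10}$$

#### A.5 Proof of equation (15)

By (14) and (A.10),
$$\frac{u_{g-1}}{W_{g,1}}=\frac Ag\,\big[1+O(1/g)\big].$$
Take $n=1$ and $m\ge1$ in (A.1). By (A.8), each of the $m-1$ brackets $[i,i']_{g-1}$ equals $u_{g-1}[1+O(m^2/g)]$. By (A.7) and (A.10), the products contribute $O(mP_g/g)=O(mW_{g,1}/g^2)$. Therefore
$$R_g(m)=W_{g,1}\Big[\frac{A(m-1)}{2g}+O\Big(\frac{m^3}{g^2}\Big)\Big].$$
Now use (A.3), together with $W_{g,1}=[1]_g[1+O(1/g)]$. For $m\ge1$, this gives
$$\frac{[m]_g-[m+1]_g}{[1]_g}=\frac A{2g}\big((m-1)B+b'(1)\big)+O\Big(\frac{m^3}{g^2}\Big).$$
Summing over $1\le m\le k$ proves (15). ∎

### B Technical results related to Lemma 2.4

Fix $y\in[0,y_c)$, and treat $E$ as a free variable. The function
$$G_y(E):=\int_0^1J\big(y+(E-y)(1-v^2)\big)\,\mathrm dv$$
is entire, of order at most $\frac12$, and $G_y(y)=J(y)>0$. Termwise integration gives $G_0(E)=\sin(2\sqrt E)/(2\sqrt E)$. For real $E>y$,
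$$2\sqrt{E-y}\;G_y(E)=\rho(y,E)=\sin(2\sqrt E)-\int_0^y\frac{J(u)}{\sqrt{E-u}}\,\mathrm du.\tag{B.1}$$

**Real zeros.** The function $\rho(y,\cdot)$ is positive on $(y,y_c]$. By (B.1), it is non-positive at $\pi^2/4$. So $G_y$ has a zero $E_1\in(y_c,\pi^2/4]$.

For $j\ge1$, put $e_j:=(j+\frac12)^2\pi^2/4$. We have $0\le J\le1$ on $[0,y]$, $y<3/2$ and $e_j>11/2$. So the integral in (B.1) is at most $3/4$ at $E=e_j$, and $G_y(e_j)$ has sign $(-1)^j$. Hence $G_y$ has a zero $E_j\in(e_{j-1},e_j)$ for every $j\ge2$.

**There are no other zeros.** Divide (B.1) by $2\sqrt E$ and continue analytically. For all complex $E$ with $|E|>y$,
$$\sqrt{1-y/E}\;G_y(E)=G_0(E)-\frac1{2E}\int_0^y\frac{J(u)}{\sqrt{1-u/E}}\,\mathrm du.$$
On the circle $|E|=e_j$ we have $|\sin(2\sqrt E)|\ge c$, and so $|G_0(E)|\ge c/\sqrt{e_j}$. For large $j$, it follows that $|G_y-G_0|<|G_0|$ on this circle. By Rouché's theorem, $G_y$ has exactly $j$ zeros inside it, counted with multiplicity. So the $E_j$ are all the zeros of $G_y$, and they are simple.

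In particular, $E(x)=E_1$, and it is analytic in $x$ by the implicit function theorem.

**Factorization.** Hadamard's theorem gives
$$\eta^x(w)=\frac{G_y(y+\ell w)}{J(y)}=(1-w)\prod_{j\ge2}(1-\beta_jw),\qquad\beta_j=\frac{E_1-y}{E_j-y}.$$
Finally, $\beta_j\le E_1/E_j\le(j-\frac12)^{-2}$, and $\sum_j\beta_j\le\ell\sum_{j\ge2}(e_{j-1}-y_c)^{-1}\le C\ell$. ∎

## References

Aggarwal, A. (2021). Large genus asymptotics for intersection numbers and principal strata volumes of quadratic differentials. *Inventiones Mathematicae* **226**, 897–1010.

Arbarello, E. and Cornalba, M. (1996). Combinatorial and algebro-geometric cohomology classes on the moduli spaces of curves. *Journal of Algebraic Geometry* **5**, 705–749.

Budd, T. and Lions, T. (2025). The tight length spectrum of large-genus random hyperbolic surfaces with many cusps. Preprint.

Budd, T. and Zonneveld, B. (2024). Topological recursion of the Weil–Petersson volumes of hyperbolic surfaces with tight boundaries. *Journal of Mathematical Physics* **65**.

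Budzinski, T. and Louf, B. (2021). Local limits of uniform triangulations in high genus. *Inventiones Mathematicae* **223**, 1–47.

Contardi, C., Dolera, E. and Favaro, S. (2024). Laws of large numbers and central limit theorem for Ewens-Pitman model. arXiv:2412.11493.

Davis, B. and McDonald, D. (1995). An elementary proof of the local central limit theorem. *Journal of Theoretical Probability* **8**, 693–701.

Dijkgraaf, R., Verlinde, H. and Verlinde, E. (1991). Loop equations and Virasoro constraints in non-perturbative two-dimensional quantum gravity. *Nuclear Physics B* **348**, 435–456.

Dubrovin, B., Yang, D. and Zagier, D. (2017). Classical Hurwitz numbers and related combinatorics. *Moscow Mathematical Journal* **17**, 601–633.

Elvey Price, A., Fang, W., Louf, B. and Wallner, M. (2025). Bivariate asymptotics via random walks: application to large genus maps. arXiv:2506.06924.

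Grushevsky, S. (2001). An explicit upper bound for Weil–Petersson volumes of the moduli spaces of punctured Riemann surfaces. *Mathematische Annalen* **321**, 1–13.

Hwang, H.-K. (1998). On convergence rates in the central limit theorems for combinatorial structures. *European Journal of Combinatorics* **19**, 329–343.

Itzykson, C. and Zuber, J.-B. (1992). Combinatorics of the modular group II: the Kontsevich integrals. *International Journal of Modern Physics A* **7**, 5661–5705.

Kapaev, A.A. (2004). Quasi-linear Stokes phenomenon for the Painlevé first equation. *Journal of Physics A* **37**, 11149–11167.

Kaufmann, R., Manin, Yu. and Zagier, D. (1996). Higher Weil–Petersson volumes of moduli spaces of stable $n$-pointed curves. *Communications in Mathematical Physics* **181**, 763–787.

Kontsevich, M. (1992). Intersection theory on the moduli space of curves and the matrix Airy function. *Communications in Mathematical Physics* **147**, 1–23.

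Manin, Yu. and Zograf, P. (2000). Invertible cohomological field theories and Weil–Petersson volumes. *Annales de l'Institut Fourier* **50**, 519–535.

Mariño, M., Schiappa, R. and Weiss, M. (2008). Nonperturbative effects and the large-order behavior of matrix models and topological strings. *Communications in Number Theory and Physics* **2**, 349–419.

Mirzakhani, M. (2013). Growth of Weil–Petersson volumes and random hyperbolic surfaces of large genus. *Journal of Differential Geometry* **94**, 267–300.

Mirzakhani, M. and Zograf, P. (2015). Towards large genus asymptotics of intersection numbers on moduli spaces of curves. *Geometric and Functional Analysis* **25**, 1258–1289.

Saad, P., Shenker, S.H. and Stanford, D. (2019). JT gravity as a matrix integral. arXiv:1903.11115.

Schumacher, G. and Trapani, S. (2001). Estimates of Weil–Petersson volumes via effective divisors. *Communications in Mathematical Physics* **222**, 1–7.

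Witten, E. (1991). Two-dimensional gravity and intersection theory on moduli space. *Surveys in Differential Geometry* **1**, 243–310.

Wolpert, S. (1983). On the homology of the moduli space of stable curves. *Annals of Mathematics* **118**, 491–523.

Zograf, P. (2008). On the large genus asymptotics of Weil–Petersson volumes. arXiv:0812.0544.
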